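\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}\newcommand{\G}{\mathbb G}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cT}{\mathcal T}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ol}{\overline}\newcommand{\pa}{\partial}\newcommand{\lam}{\lambda}
\newcommand{\tube}[1]{\mathopen]#1\mathclose[}
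\newcommand{\an}[1]{\langle #1\rangle}
\newcommand{\dg}[1]{\langle #1\rangle^{\dagger}}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Cone}{Cone}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Relative rigid cohomology without properness]
{Relative Rigid Cohomology without Properness\\ and without Frobenius Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Berthelot's conjecture on relative rigid cohomology to smooth
morphisms which need not be proper, with coefficients which need not have a
Frobenius structure. If an overconvergent isocrystal has finite dimensional
cohomology on the smooth subvarieties of the fibers, we prove that its relative
rigid cohomology is constructible and commutes with all base changes, and that
it is overconvergent as soon as it is coherent over curves. For families with an
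affine immersion into a projective space, we show that coherence follows from
the constancy of one semicontinuous integer attached to the fibers.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $V$ be a complete discrete valuation ring of mixed characteristic $(0,p)$
with perfect residue field $k$. Let $f:X\to Y$ be a smooth morphism of varieties
over $k$ and $\cE$ an overconvergent isocrystal on $X$. For proper $f$,
Berthelot's conjecture predicts that the relative rigid cohomology of $\cE$ is
an overconvergent isocrystal on $Y$. The liftable case is due to Berthelot
\cite{Be1} and Tsuzuki \cite{Ts3}. Shiho \cite[5.13--5.15]{Sh1} proved a version
of the conjecture when $f$ has a nice log smooth compactification to which $\cE$
extends, and further versions in \cite{Sh2}. The conjecture was then proved by
Ertl--Vezzani \cite{EV} for trivial $\cE$ and by Qin \cite{Qin} for arbitrary
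$\cE$. (Qin also reports an independent proof by D'Addezio.)

For non-proper $f$, the general results known to us need a Frobenius structure.
Generic coherence was proved by Kedlaya \cite{Ke1} for the affine line and by
Shiho \cite{Sh3} in general. Lazda \cite{La2} proved that the constructible
isocrystals of Le Stum \cite{LS2} which are of Frobenius type are stable under de
Rham direct images. For curves with a good compactification, Lazda \cite{La1}
proved an analogue of the theorem of Deligne--Laumon \cite{Lau}; an earlier
result in this direction is in \cite{Ke2}. These works rest on the $p$-adic
local monodromy theorem or on semistable reduction. Without Frobenius structure
there is a real obstruction: because of Liouville exponents, even a single curve
can have infinite dimensional cohomology.

The purpose of this paper is to remove properness without imposing a Frobenius
structure. We call $\cE$ \emph{fiberwise finite} if it has finite dimensional
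rigid cohomology on the smooth subvarieties of the fibers of $f$ (Definition
\ref{ff}). This is automatic if $f$ is proper or if $\cE$ is an $F$-isocrystal,
and it holds for Kummer isocrystals with irrational algebraic exponents
(Proposition \ref{examples}). Our first main result is that, for fiberwise
finite $\cE$, the relative rigid cohomology commutes with every base change of
triples and is an overconvergent isocrystal on each member of a finite partition
of $Y$. Conversely, if this holds for all smooth subfamilies, then $\cE$ is
fiberwise finite (Theorem \ref{main1}). The second is that each cohomology sheaf
is then an overconvergent isocrystal on all of $Y$ if and only if it is coherent
over formal lifts of smooth curves (Theorem \ref{main2}). The third concerns
families with an affine immersion $X\to\PP^N_Y$. The Euler characteristics of
the general linear sections of the fibers define a lower semicontinuous function
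$\delta$ on $Y$, and $\delta$ is locally constant if and only if the conclusion
of Berthelot's conjecture holds for $f$ and its general linear sections (Theorem
\ref{main3}). Here `the conclusion' is the strong form \cite[Conjecture
5.3]{Sh1}, for pairs over $\Spf V$. We do not treat the more general bases
allowed in \cite{Sh1}. In relative dimension at least two, we do not know
whether finiteness on the fibers alone implies constructibility.

The content of each section is as follows. In Section 1, we reduce coherence and
base change to the finite generation of certain modules. In Section 2, we treat
curves. This is the heart of the paper: we reduce the degree of differential
forms by explicit operators, and we carry the estimates from the generic fiber
to a strict neighborhood by the three circles theorem. The use of polynomials in
$x\,d/dx$ together with interpolation goes back to Kedlaya's treatment of
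unipotent modules \cite{Ke1}. We also use ideas from Dwork's construction of
exponents \cite{Dw} and from the factorization theorem of Dwork--Robba
\cite{DR1}. In Section 3, we reduce the general case to curves by exponential
twists, in the spirit of Dwork, Katz \cite{Ka}, Noot-Huyghe \cite{NH} and
Kedlaya \cite{Ke2}. In Section 4, we prove the criteria for coherence. The use
of linear sections there is modeled on complex equisingularity theory
\cite{Te,Ti}.

\section*{Convention}

\noindent
(1) $K$ is the fraction field of $V$ and $\varpi$ a uniformizer. Varieties are
separated $k$-schemes of finite type. Pairs and triples are as in \cite[\S5]{Sh1},
over $\Spf V$, and we write $\cZ$ for a triple $(Z,\ol Z,\cZ)$. A \emph{family}
is a morphism of pairs $f:(X,\ol X)\to(Y,\ol Y)$ with $\ol X\to\ol Y$ proper and
$X\to Y$ smooth. We do not assume $f^{-1}(Y)=X$, so every smooth morphism of
varieties underlies a family. A \emph{subfamily} consists of a morphism of pairs
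$(Y',\ol Y')\to(Y,\ol Y)$ and a locally closed subscheme of $X\times_YY'$ smooth
over $Y'$, with its closure in $\ol X\times_{\ol Y}\ol Y'$. We denote by $\cE$
an overconvergent isocrystal on $(X,\ol X)/K$, and also its pull-backs.

\noindent
(2) Rigid spaces are regarded as adic spaces, as in \cite[\S1]{La2}. The tube
$\tube S$ is the set of points whose rank one generization specializes into $S$,
with the restriction of the structure sheaf. Thus $\tube Z$ is closed in
$\tube{\ol Z}$, and $j_Z^\dagger\cO$-modules are the same as
$\cO_{\tube Z}$-modules.

\noindent
(3) We put $|p|=1/p$ and $\pa^{[i]}=\pa^i/i!$. We fix $\pi$ with $\pi^{p-1}=-p$,
so that $1\le|i!/\pi^i|\le pi$ for $i\ge1$. When $\pi$ occurs we extend scalars
to $K(\pi)$; this affects neither the vanishing nor the finite generation of
cohomology. The letter $c$ denotes positive constants.

\section{Relative rigid cohomology of smooth families}

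In this section, we describe relative rigid cohomology by explicit complexes and
prove a base change property for them. For a family $f$ and a triple $\cZ$ over
$(Y,\ol Y)$, put
\[
\cH^q(X,\cE)_{\cZ}:=
R^qf_{(X\times_YZ,\ol X\times_{\ol Y}\ol Z)/\cZ,\rig*}\cE .
\]
We use freely the following facts (\cite[\S10]{ChT}, \cite[Chapters 6--8]{LS1}).
These sheaves are functorial and local on $\cZ$. Neither they nor the category
of coefficients depend on the choice of $\ol X$. A finite open covering of $X$
gives a \v Cech spectral sequence.

\begin{defn}
A system on $(Y,\ol Y)$ is a collection of $\cO_{\tube Z}$-modules $\cM_\cZ$,
one for each triple over $(Y,\ol Y)$, with transitive maps
$g^*\cM_\cZ\to\cM_{\cZ'}$ for the morphisms $g:\cZ'\to\cZ$. It is a crystal if
all these maps are isomorphisms. A crystal is constructible if $Y$ is a finite
disjoint union of locally closed subvarieties $S$ such that the restriction to
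each $(S,\ol S)$ is an overconvergent isocrystal.
\end{defn}

Overconvergent isocrystals are the crystals with coherent terms, and these terms
are locally free \cite[Chapter 7]{LS1}. Hence overconvergent isocrystals are
stable under kernels, cokernels and extensions in the category of systems.
Looking at stalks, we get the same for constructible crystals. A constructible
crystal has free stalks, and its rank is a constructible function on $Y$.

If $\ol Y$ is closed in a smooth affine formal scheme $\cY$, a crystal $\cM$ is
an overconvergent isocrystal as soon as $\cM_\cY$ is coherent. Indeed, by
smoothness, an affine formal model of a small affinoid in any $\tube{\ol Z}$
defines a triple which maps to $\cY$.

Assume that $\ol Y$ is closed in $\cY=\Spf A$ and that $X$ is affine. Lift $X$
to a smooth $A$-algebra $B$ \cite[Tag 07M8]{St} with generators $z_1,\dots,z_m$.
Let $\cP$ be the completion of the closure of $\Spec B$ in $\PP^m_A$. We may
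take $\ol X=\cP\times_\cY\ol Y$. For a triple $\cZ$ over $(Y,\ol Y,\cY)$, let
$u:(\cP\times_\cY\cZ)_K\to\cZ_K$ be the projection. For an affinoid open
$T\subset\tube{\ol Z}$, let $X_{T,\rho}$ be the affinoid
$\{|z_i|\le\rho\}$ in $u^{-1}(T)$. Then $\cE$ is defined on $X_{T,\rho}$ for
$\rho>1$ close to $1$, and we put
\[
C(T):=\varinjlim_{\rho\to1}
\Gamma(X_{T,\rho},\cE\otimes\Omega^\bullet_{X_{T,\rho}/T}).
\]

\begin{lem}\label{local}
In this situation, $\cH^q(X,\cE)_\cZ$ is the restriction to $\tube Z$ of the
sheaf associated to $T\mapsto H^q(C(T))$. For an arbitrary family and a locally
closed $S\subset Y$, the restriction of $\cH^q(X,\cE)_\cZ$ to
$\tube{Z\times_YS}$ is the value of $\cH^q(X,\cE)$ on
$(Z\times_YS,\ol Z\times_{\ol Y}\ol S,\cZ)$.
\end{lem}

\begin{proof}
Let $t\in\tube Z$, and let $G\subset\tube Z$ be its set of generizations. As $u$
is quasi-compact and quasi-separated, the stalk at $t$ is the de Rham cohomology
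of $u^{-1}(G)\cap\tube{X\times_YZ}$. This set is the intersection of the
$X_{T,\rho}$ with $t\in T$ and $\rho>1$. The first assertion follows from the
continuity of cohomology on spectral spaces and the acyclicity of affinoids. The
second is reduced to the first by the \v Cech spectral sequence.
\end{proof}

We will use the following consequence of the theorems of Baire and Banach.
\begin{quote}
$(*)$ If a Banach space is the union of the images of countably many continuous
linear maps from Banach spaces, then one of these maps is surjective and open.
\end{quote}

\begin{lem}\label{homotopy}
Let $A_1\to A_2\to\cdots$ be Banach $K$-algebras with colimit $A_\infty$. Let
$C_1\to C_2\to\cdots$ be uniformly bounded complexes, with continuous maps, such
that the terms of $C_n$ are direct summands of orthonormalizable Banach
$A_n$-modules. Assume that the cohomology of $C=\varinjlim C_n$ is finite
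projective over $A_\infty$. Then, for any compatible system of Banach
$A_n$-algebras $B_n$,
\[
H^q(C)\otimes_{A_\infty}\varinjlim B_n\;\cong\;
H^q(\varinjlim C_n\widehat\otimes_{A_n}B_n).
\]
\end{lem}

\begin{proof}
There is a quasi-isomorphism $\bigoplus H^q(C)[-q]\to C$, and it is defined at a
finite level. Taking its cone, we may assume that $C$ is acyclic. It suffices to
show that, for each $n$, some $\iota:C_n\to C_m$ has a continuous $A_n$-linear
null-homotopy $h$. Suppose that $h$ is constructed in degrees $>q$. Then
$\iota-hd$ maps $C_n^q$ to the space $Z^q_m$ of cocycles. By $(*)$, the map
$Z^q_m\times_{C^q_{m'}}C^{q-1}_{m'}\to Z^q_m$ is surjective and open for some
$m'$. By the hypothesis on $C^q_n$, the map $\iota-hd$ lifts along it. This
gives $h$ in degree $q$, with $m'$ in place of $m$.
\end{proof}

Now let $\Spf A$ be smooth over $V$. For a smooth $A$-algebra $B$ with
generators $z_i$, let $B_\rho$ be the affinoid algebra of $\{|z_i|\le\rho\}$.
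The $K$-algebra $B^\dagger:=\varinjlim_{\rho>1}B_\rho$ is Noetherian \cite{Fu}.
For a $B^\dagger$-module $M$ we put $M\dg t=M\otimes_{B^\dagger}B[t]^\dagger$.
By an \emph{overconvergent module} we mean the finite projective
$B^\dagger$-module with integrable connection realizing an overconvergent
isocrystal. In terms of \'etale coordinates, the condition is the following
\cite[2.2.13]{Be2}: for each $b>1$, we have
$\|\pa^{[\nu]}\|_\rho=O(b^{|\nu|})$ for all $\rho$ close to $1$. It can be
checked on generators. For $g\in B$, the Dwork module
$\cL(g)=(B^\dagger,d+\pi\,dg)$ is overconvergent.

Let $B_0\to B$ be a smooth map of smooth $A$-algebras lifting $X\to Y$, with
$\ol Y$ proper over $A/\varpi$, and let $M$ realize $\cE$. We put
$C(X,\cE):=M\otimes\Omega^\bullet_{B/B_0}$. This complex computes the
hypercohomology of $\tube Y$ with values in $Rf_{\rig*}\cE$, and coherent
modules on $\tube Y$ are acyclic. So, \emph{if the $\cH^q(X,\cE)$ are
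overconvergent isocrystals, the $H^q(C(X,\cE))$ are the corresponding finite
projective $B_0^\dagger$-modules}.

If $X$ is finite \'etale over $\A^d_Y$, then $B^\dagger$ is finite \'etale over
$B_0^\dagger\dg{x_1,\dots,x_d}$, and the same holds for cofinal systems of
affinoid strict neighborhoods. Over the latter ring $M$ realizes the direct
image of $\cE$ \cite[5.1]{Ts2}. Replacing $\cE$ by this direct image changes
neither $C(X,\cE)$ nor the complexes $C(T)$.

\begin{prop}\label{fg}
Assume that $\ol Y=\Spec A/\varpi$, that $B_0=A[1/h]$, and that $X$ is finite
\'etale over $\A^d_Y$. If $C(X,\cE)$ has finitely generated cohomology over
$B_0^\dagger$, then the $\cH^q(X,\cE)$ are overconvergent isocrystals.
\end{prop}

\begin{proof}
The modules $H^q(C(X,\cE))$ carry the Gauss--Manin connection, so they are
projective. Let $\cZ$ be a triple over $\Spf A$. Apply Lemma \ref{homotopy} to
the algebras $\cO(T\cap\{|h|\ge1/\rho\})$. With Lemma \ref{local}, this gives
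$\cH^q(X,\cE)_\cZ=H^q(C(X,\cE))\otimes_{B_0^\dagger}\cO_{\tube Z}$, functorially
in $\cZ$. Every triple maps locally to $\Spf A$, so we are done.
\end{proof}

\section{Relative rigid cohomology of curves}

In this section, we prove that finiteness on the generic fiber of the affine
line spreads out to an open set of the base.

Let $A=V\an{y_1,\dots,y_n}$ and $h\in A\setminus\varpi A$. To \emph{shrink}
means to replace $h$ by a multiple of it which is not in $\varpi A$. Let $L$ be
the completion of $K(y)$ for the Gauss norm. Let $A_\lam$ be the algebra of
$\{|h|\ge1/\lam\}$, and put $A^\dagger=\bigcup_{\lam>1}A_\lam$. Choose a
decomposition of $V$-modules $A=hA\oplus\Lambda$. An element of $A_\lam$ is
uniquely a sum $\sum_{i\ge0}a_ih^{-i}$ with $a_0\in A[1/p]$ and
$a_i\in\Lambda[1/p]$ for $i>0$. We use the submultiplicative norm
$\max|a_i|\lam^i$, which is the Gauss norm for $\lam=1$.

For a Laurent series $g=\sum g_ix^i$ we put $|g|_{\lam,r}=\sup|g_i|_\lam r^i$
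and $|g|_r=|g|_{1,r}$. The latter also makes sense for coefficients in $L$. The
function $\log|g|_{\lam,r}$ is convex in $(\log\lam,\log r)$ and increasing in
$\lam$. If it is finite for some $\lam>1$, then $|g|_{\lam,r}\to|g|_r$ as
$\lam\to1$.

\begin{thm}\label{curve}
Let $N$ be an overconvergent module over $A^\dagger\dg x$, and put
$\pa=\pa/\pa x$ and $N_L=N\otimes L\dg x$. Assume that $N_L/\pa N_L$ is finite
dimensional. Then, after shrinking, the kernel and the cokernel of $\pa$ on $N$
are finitely generated over $A^\dagger$.
\end{thm}

We make some preparations. The module $N$ is the image of an idempotent matrix
$e$ over some $A_\lam\an{x/\rho}$. As $L\an{x/\rho}$ is principal, we can write
$e=UU'$ with $U'U=1$ over that ring. Approximating $U$ and $U'$ by matrices over
$K(y)[x]$, we see that $N$ becomes free after shrinking. We fix a basis, of
cardinality $R$, and use it to define norms. Put $\theta=x\pa=\theta_0+G$, where
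$\theta_0=x\,d/dx$ acts on coordinates. Then $N_L=\theta N_L+\Gamma$ for a
finite dimensional $\Gamma$.

Take $\rho>1$ close to $1$. Then $G$ is defined over some $A_\lam\an{x/\rho}$,
and $\Gamma\subset L\an{x/\rho}^R$. Moreover, on $1<|x|<\rho$ we have the
decomposition of Christol--Mebkhout (\cite{CM}, \cite[\S12.6]{Ke3})
\[
N_L=N^0\oplus N^1 .
\]
At $|x|=r$, the intrinsic subsidiary radii of $N^0$ are $1$, and those of $N^1$
are $r^{-b_i}$ with constants $b_i>0$. Let $\Pi$ be the projector onto $N^0$.

The operator $\theta$ is bijective on the sections of $N^1$ over any open
subannulus. Indeed, $N^1$ has no horizontal section, and an extension of the
trivial module by $N^1$ splits by the decomposition theorem for open annuli
\cite[\S12.4]{Ke3}. For a basis vector $v$ and $j\ge0$, put
\[
w=\Pi v,\qquad u'_j=\theta^{-1}(x^j(v-w))\in N^1 .
\]
The open mapping theorem gives
\begin{equation}\label{wild}
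|u'_j|_r=O(s^j)\qquad(1<r<s<\rho).
\end{equation}

We call a sequence $(g_j)$ of vectors of Laurent series \emph{moderate} if
$|g_j|_s$ grows at most exponentially in $j$ for each $s\in(1,\rho)$, and so does
$|g_j|_{\lam_0,r_0}$ for one pair $(\lam_0,r_0)$ with $\lam_0>1$.

\begin{lem}\label{circles}
Let $(g_j)$ be moderate, $r\in(1,\rho)$ and $b>\limsup|g_j|_r^{1/j}$. Then there
is $\lam>1$ such that $g_j$ converges at $(\lam,r)$ and $|g_j|_{\lam,r}\le b^j$
for all large $j$.
\end{lem}

\begin{proof}
For $\lam_1>1$ close to $1$, the point $(\lam_1,r)$ lies, in logarithmic
coordinates, inside a segment joining $(\lam_0,r_0)$ to some $(1,s)$. So $g_j$
converges there and $|g_j|_{\lam_1,r}$ grows at most exponentially. Now use
convexity between $(1,r)$ and $(\lam_1,r)$.
\end{proof}

Fix $r_0\in(1,\rho)\setminus p^\Q$. The Laurent series over $L$ which converge
at $r_0$ form a complete valued field $F$. Let $S_\lam\subset F$ be the Banach
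algebra of those which converge at $(\lam,r_0)$. The union $S$ of the $S_\lam$,
over all $\lam>1$ and all shrinkings, is dense in $F$.

\begin{lem}\label{robba}
Let $\Theta=\theta_0+H$ define a differential module $F^m$ whose intrinsic radii
are all $<1$. There are $\epsilon,c>0$ with the following property. If $H'$ is a
matrix over $S$ with $|H'-H|<\epsilon$, then, after shrinking and for $\lam$
close to $1$, the operator $\theta_0+H'$ on $S_\lam^m$ has a right inverse of
norm at most $c$.
\end{lem}

\begin{proof}
Give the ring $D$ of differential operators $\sum P_i\binom{\theta_0}{i}$ over
$F$ the norm $\max|P_i|$. It is submultiplicative, and the transposition
$\theta_0\mapsto-\theta_0$ is an isometry. The quotient of $D^m$ by the closure
of $D^m\cdot{}^t\Theta$ is a quotient of the given differential module. It has a
norm for which all the $\binom{\theta_0}{i}$ are bounded by $1$. By the
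hypothesis on the radii, it is zero. Transposing, we find a matrix $P$ over $D$
with $\|\Theta P-1\|<1$, and we may take its coefficients in $S$. This
inequality persists for $H'$ close to $H$, and then over $S_\lam$ for $\lam$
close to $1$. The geometric series gives the right inverse, with $c=2\|P\|$.
\end{proof}

\begin{lem}\label{spread}
After shrinking, the sequences $(x^jw)$ and $(u'_j)$ are moderate.
\end{lem}

\begin{proof}
In a basis of $N\otimes F$ adapted to the decomposition, $\theta$ has a block
diagonal matrix with blocks $H_0,H_1$. Approximate this basis by a basis over
$S$. The matrix becomes
$\left(\begin{smallmatrix}H_0'&B\\ C&H_1'\end{smallmatrix}\right)$, as close to
the previous one as we like. The graph of a matrix $U$ is stable under $\theta$
if and only if
\[
\theta_0U+H_1'U-UH_0'=UBU-C .
\]
All the radii of $\Hom(N^0,N^1)\otimes F$ are $<1$. So, by Lemma \ref{robba},
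the left side has a right inverse on $S_\lam$ whose norm is bounded by a constant
$c$ independent of the approximation. If $|B|,|C|<1/c$, the contraction
principle gives a solution over $S_\lam$ with $|U|\le c|C|$.

If $U$ is small, its graph meets $N^1\otimes F$ trivially. Since $N^0\otimes F$
and $N^1\otimes F$ have no common constituent, the graph is $N^0\otimes F$. The
same applies to $N^1$. So the decomposition is defined over $S_\lam$, with free
summands, and $w\in S_\lam^R$. By Lemma \ref{robba} again, after shrinking,
$\theta u=x^j(v-w)$ has a solution of norm $O(r_0^j)$ in the second summand over
$S_\lam$. It equals $u'_j$, because $\theta$ is injective on $N^1\otimes F$.
Together with \eqref{wild}, this proves the lemma.
\end{proof}

From now on we do not shrink. The next lemma concerns only the generic fiber. It
is essential that the polynomials in it have constant coefficients and linearly
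bounded degree.

\begin{lem}\label{poly}
Let $r\in(1,\rho)$. There are $Q_j\in\Q[z]$ of degree $O(j)$ such that
\[
Q_j(0)=1,\qquad \sup_{\Z_p}|Q_j|\le r^{j/4},\qquad
\limsup_j|Q_j(\theta)x^jw|_r^{1/j}<r .
\]
\end{lem}

\begin{proof}
\emph{Step 1: functions of $\theta$.} By the theorem of Dwork--Robba
(\cite{DR2}, \cite[\S18.2]{Ke3}), the norm of $\binom\theta i=x^i\pa^{[i]}$ on
$N^0$ at a radius $s$ is at most $c_s(i+1)^R$. The functions
$\phi=\sum a_i\binom zi$ on $\Z_p$ with $|a_i|(i+1)^R\to0$ form a Banach algebra
for the norm $\|\phi\|=\max|a_i|(i+1)^R$. It acts on $N^0$ by
$\phi\mapsto\phi(\theta)$, and we have
\[
|\phi(\theta)u|_s\le c_s\|\phi\|\,|u|_s,\qquad \phi(\theta)x=x\,\phi(\theta+1).
\]
For a polynomial $Q$ we have $\|Q\|\le(\deg Q+1)^R\sup_{\Z_p}|Q|$. If $Q$
vanishes at $b\in\Z_p$, then $\sup|Q/(z-b)|\le\deg Q\cdot\sup|Q|$.

Let $e_{n,a}$ be the projector given by the characteristic function of
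$a+p^n\Z_p$. By Amice's theorem \cite{Am}, the $i$-th Mahler coefficient of
$(z-a)^e1_{a+p^n\Z_p}$ has absolute value at most
$p^{-ne}|\lfloor i/p^n\rfloor!|$. So there are constants $c_s'$, independent of
$n,a,e$, with
\begin{equation}\label{amice}
|(\theta-a)^ee_{n,a}u|_s\le c'_s\,p^{n(R-e)}|u|_s\qquad(e\ge0).
\end{equation}

\emph{Step 2: concentration.} Call $a\in\Z/p^j$ \emph{significant} if
$|e_{j,a}w|_r>p^{-j}$. We claim that there is an integer $M$ such that, for
large $j$, the significant classes are covered by $R$ intervals of $4Mj+1$
consecutive integers.

Fix $1<r_-<r<r_+<\rho$. By \eqref{amice} at $r_\pm$, there is an integer $M_0$
such that, for large $j$, the terms of $e_{j,a}w$ of degree outside
$[-M_0j,M_0j]$ have norm at most $p^{-j(R+2)}$ at $r$. Put $M=RM_0$. If the
claim fails, there are significant classes $a_0,\dots,a_R$ such that the $a_l+i$
with $|i|\le Mj$ are all distinct in $\Z/p^j$. Since
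\[
(R+1)(2Mj+1)>R\,(2(M+M_0)j+1),
\]
the vectors $x^ie_{j,a_l}w$ become linearly dependent over $L$ when the small
terms just mentioned are dropped. So there are $b_{li}\in L$ with
$\beta:=\max|b_{li}|r^i>0$ and
$|\sum b_{li}x^ie_{j,a_l}w|_r\le\beta p^{-j(R+2)}$. Take $(l,i)$ attaining
$\beta$ and apply $e_{j,a_l+i}$, which isolates this term. We get
$\beta p^{-j}<c'_r\beta p^{-2j}$, which is false for large $j$. The claim
follows.

Shifting by $j$, we obtain intervals $I_1,\dots,I_R$ such that
$|e_{j,a}x^jw|_r\le p^{-j}r^j$ for each class $a$ which meets none of them.

\emph{Step 3: the polynomial.} Fix $\epsilon\in(0,1)$ with
$p^{R(R+2)\epsilon}\le\min(r^{1/4},p^{1/2})$, and put
$m=\lfloor\epsilon j\rfloor$. Let $b_l\in I_l$ have minimal absolute value. The
polynomial $\prod_{b\in I_l\setminus\{b_l\}}(1-z/b)$ is bounded by $1$ on
$\Z_p$. Indeed, $|b|\ge|b-b_l|$, and a product of $i$ consecutive integers is
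divisible by $i!$. Multiply this polynomial by $1-z/b_l$ if $|b_l|>p^{-m}$. Let
$P$ be the product of the results over $l$, and put $Q=Q_j=P^{R+1}$. (For small
$j$, put $Q_j=1$.) Then $Q(0)=1$, $\deg Q=O(j)$ and
$\sup|Q|\le p^{R(R+1)m}\le r^{j/4}$.

Consider a class $a\in\Z/p^j$ which is not divisible by $p^m$. If it meets some
$I_l$, it contains a root $b$ of $P$; we then factor $(z-b)^{R+1}$ out of $Q$ and
use \eqref{amice}. Otherwise we use Step 2. Summing over these classes, we get
\begin{equation}\label{far}
|Q(\theta)(1-e_{m,0})x^jw|_r\le j^{O(1)}p^{R(R+1)m-j}r^j
\le j^{O(1)}p^{-j/2}r^j .
\end{equation}

\emph{Step 4: the classes near $0$.} Here we use the finiteness hypothesis. Fix
an integer $e$, to be chosen below. We have $N_L=\theta^eN_L+\Gamma'$, where
$\Gamma'=\sum_{i<e}\theta^i\Gamma$ is a finite dimensional subspace of
$L\an{x/\rho}^R$. Apply $(*)$ to $L\an{x/r^{1/2}}^R$. We find
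$s\in(1,r^{1/2})$ and decompositions
\[
x^jv=\theta^ey_j+g_j,\qquad g_j\in\Gamma',\qquad
|y_j|_s,\ |g_j|_\rho=O(r^{j/2}).
\]
Put $t_j=e_{m,0}\Pi(x^jv-g_j)=\theta^ee_{m,0}\Pi y_j$. By \eqref{amice},
\[
|t_j|_s=O(p^{m(R-e)}r_+^j),\qquad |t_j|_{r_+}=O(p^{mR}r_+^j).
\]
We have $r=s^\tau r_+^{1-\tau}$ with $\tau\ge\tau_0:=\log(r_+/r)/\log r_+$, and
$\tau_0$ does not depend on $e$. So $|t_j|_r=O(p^{m(R-\tau_0e)}r_+^j)$, which is
bounded if $e$ is large enough. Also $|e_{m,0}\Pi g_j|_r=O(p^{mR}r^{j/2})$.
Hence
\[
|Q(\theta)e_{m,0}x^jw|_r\le j^{O(1)}p^{R(R+2)m}r^{j/2}\le j^{O(1)}r^{3j/4}.
\]
This and \eqref{far} prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curve}]
The kernel of $\pa$ embeds in $N/xN$, so it is finitely generated. For the
cokernel, it suffices to treat $N/\theta N$, which contains
$xN/\theta N\cong N/\pa N$.

Let $r\in(1,\rho)$ and $r'=r^{1/2}$. With $Q_j$ as in Lemma \ref{poly}, put
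\[
z_j=Q_j(\theta)x^jw,\qquad u_j=u'_j+\Bigl(\frac{1-Q_j}{z}\Bigr)(\theta)\,x^jw .
\]
Then $x^jv=\theta u_j+z_j$. The $Q_j$ have degree $O(j)$ and exponentially
bounded coefficients, and $\theta$ is bounded on $S_\lam^R$ and at each radius.
So $(u_j)$ and $(z_j)$ are moderate by Lemma \ref{spread}. By \eqref{wild} and
Step 1 above, $\limsup|u_j|_{r'}^{1/j}\le r^{3/4}$. Hence Lemma \ref{circles}
gives $\gamma<1$ and $\lam>1$ such that $|u_j|_{\lam,r'}$ and $|z_j|_{\lam,r}$
are at most $(\gamma r)^j$ for large $j$.

Write $g=g^++g^-$, where $g^+$ is the part of degree $\ge0$. Then
\[
x^jv=\theta(u_j^+)+(Gu_j^-+z_j)^+ ,\qquad |u_j^-|_{\lam,r}\le|u_j|_{\lam,r'}.
\]
So there is $J(r)$ such that, for $j\ge J(r)$, for all basis vectors $v$ and for
all $\lam$ close to $1$, the last summand has norm at most $r^j/2$ at
$(\lam,r)$, while $|u_j^+|_{\lam,r'}\le r^j$. By successive approximation, every
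element of $A_\lam\an{x/r}^R$ is congruent modulo $\theta(A_\lam\an{x/r'}^R)$ to
a polynomial of degree $<J(r)$.

Every element of $N$ lies in such a module, so it is congruent to a polynomial.
Applying the result for $r=r_0$ to this polynomial, we see that $N/\theta N$ is
generated by the $x^jv$ with $j<J(r_0)$.
\end{proof}

\section{Constructibility of relative rigid cohomology}

In this section, we prove our first main theorem. The idea is that the
cohomology of an affine space relative to a suitable hypersurface is the
cohomology of an overconvergent module on $\G_m$. We begin with a division
lemma.

\begin{lem}\label{division}
Let $M$ be a finite projective $B^\dagger$-module. Let $\Theta$ be an operator
on $M$ such that, for each $b>1$, we have $\|\Theta^i\|_\rho=O(b^i)$ for all
$\rho$ close to $1$. Then $t-\Theta$ is injective on $M\dg t$, and
$M\dg t=M\oplus(t-\Theta)M\dg t$.
\end{lem}

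\begin{proof}
For $g=\sum m_it^i$, put $\mathrm{ev}(g)=\sum\Theta^im_i$ and
$\eta(g)=\sum_i\sum_{a+a'=i-1}t^a\Theta^{a'}m_i$. If
$|m_i|_\rho=O(\rho^{-i})$, we take $1<b<\rho$ and see that both sums converge at
any radius $\rho'\le b$ close to $1$. We have $\eta(t-\Theta)=1$,
$(t-\Theta)\eta=1-\mathrm{ev}$ and $\mathrm{ev}\circ(t-\Theta)=0$.
\end{proof}

The hypothesis holds for multiplication by an element of $B$, for $\pa/\pi$ if
$\pa$ is a coordinate derivation acting on an overconvergent module, and for a
product of two commuting operators of these kinds.

Let $B_0\to B$, $X\to Y$ and $M$ be as in Section 1. Let $u\in B$ define a
divisor $X_u\subset X$ which is smooth over $Y$. Put $C=C(X,\cE)$ and
$C_u=C(X_u,\cE)$. Let $\cD$ be the de Rham complex, relative to $B_0$, of
$M\dg{\xi^{\pm1}}\otimes\cL(\xi u)$.

\begin{prop}\label{dwork}
There is a quasi-isomorphism $\cD\simeq\Cone(C\to C_u)[-2]$.
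\end{prop}

\begin{proof}
Let $\cD^+\subset\cD$ be the subcomplex defined by $M\dg\xi$. The map
$t^i\mapsto(\pa_\xi/\pi)^i\xi^{-1}$ identifies $M\dg t$ with
$M\dg{\xi^{\pm1}}/M\dg\xi$, and $\pi(t+u)$ with $\pa_\xi+\pi u$. So, by Lemma
\ref{division}, the map $\alpha\mapsto(d\xi/\xi)\wedge\alpha$ is a
quasi-isomorphism $C[-1]\to\cD/\cD^+$. Therefore $\cD$ is the cone of the
connecting map
\[
\iota:C[-2]\to\cD^+,\qquad\alpha\mapsto\pi\,du\wedge d\xi\wedge\alpha .
\]
On the kernel $C'=uC+du\wedge C$ of $C\to C_u$, the map $\iota$ has the
null-homotopy $\alpha\mapsto-(du/u)\wedge\alpha$. So $\iota$ extends to
$\ol\iota:\Cone(C'\to C)[-2]\to\cD^+$, and it suffices to prove that $\ol\iota$
is a quasi-isomorphism. By \v Cech resolutions, this is local on $X$.

Where $u$ is a unit, $C_u=0$, and $\pa_\xi+\pi u$ has the inverse
$\sum_i(\pi u)^{-i-1}(-\pa_\xi)^i$ on $M\dg\xi$. So both sides are acyclic. Near
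a point of $X_u$, we may take $u$ as one of the relative \'etale coordinates. By
Lemma \ref{division}, $\pa_u+\pi\xi$ is injective on $M\dg\xi$ with cokernel
$M$, and $\pa_\xi+\pi u$ acts on this cokernel as $\pi u$. Taking the
coefficient of $du\wedge d\xi$, we thus get a quasi-isomorphism
$\cD^+\to C_u[-2]$. Its composite with $\ol\iota$ is $\pi$ times the natural
quasi-isomorphism.
\end{proof}

\begin{lem}\label{elliptic}
Let $A,h$ be as in Section 2 and $B=A[1/h,\xi^{\pm1},x_2,\dots,x_d]$. Let $M$ be
an overconvergent module over $B^\dagger\dg x$. If $m$ is large and prime to
$p$, then $\pa/\pa x$ is injective on $M\otimes\cL(\xi x^m)$, and its cokernel
is an overconvergent module over $B^\dagger$.
\end{lem}

\begin{proof}
The operator is $\pa'=\pa+\pi m\xi x^{m-1}$ on $M$. Write $M$ as a direct
summand of a free module, and let $v_i\in M$ be the projections of the basis
vectors. We use the norms $|\ |_{\lam,r}$ and $|\ |_r=|\ |_{1,r}$, where $\lam$
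now refers to $B_\lam$. The sequence $|\pa^{[a]}v_i|_r$ is subexponential for
$r=1$ and at most exponential for some $r=\rho>1$. By convexity and the Leibniz
rule, there is $\beta$ such that $\|\pa^{[a]}\|_r=O(r^{\beta a})$ for every
$r\in(1,\rho)$. Take $m>\beta+1$ and $r\notin p^\Q$.

Define $\phi_a\in K[\xi,x]$ by $\exp(\pi\xi((x+t)^m-x^m))=\sum\phi_at^a$. Its
leading term gives $|\phi_a|_r\ge r^{(m-1)a}/(pa)$. If $\pa'v=0$, then
$\pa^{[a]}v=\phi_a(-\xi,x)v$. As $|\ |_r$ is multiplicative, this forces $v=0$.

The monomials of $\phi_a$ are multiples of $\xi^lx^{ml-a}$. So exactly one of
them, say $\mu\xi^lx^J$, is dominant at $r$. Integration by parts gives
$\phi_av\equiv(-1)^a\pa^{[a]}v$ modulo $\pa'M$, with a primitive which depends
boundedly on $v$. Hence
\[
\mu\xi^lx^{J+j}v_i\equiv(\mu\xi^lx^J-\phi_a)x^jv_i+(-1)^a\pa^{[a]}(x^jv_i).
\]
Fix $a$ large, and then take $\lam$ close to $1$. By the Leibniz rule, there is
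$\gamma<1$ such that, for all $j\ge0$, the vector $x^{J+j}v_i$ is congruent to a
combination of the generators whose coefficients have norm at most
$\gamma r^{J+j}$ at $(\lam,r)$. As at the end of Section 2, the cokernel $\cG$
of $\pa'$ is finitely generated. The same approximation shows that the projection
$M_{\lam,r}\to\cG_\lam$ is bounded when $\lam$ is close to $1$, depending on
$r$. The other derivations induce an integrable connection on $\cG$, so $\cG$ is
projective. The growth condition passes to its generators by the boundedness of
the projection.
\end{proof}

\begin{defn}\label{ff}
We say that $\cE$ is fiberwise finite if $H^*_\rig(Z/L,\cE)$ is finite
dimensional whenever $L$ is a complete discretely valued extension of $K$ with
residue field $\kappa$, $\Spec\kappa\to Y$ is a point, and $Z$ is a smooth
locally closed subscheme of the fiber $X_\kappa$.
\end{defn}

This property passes to subfamilies and to finite \'etale direct images. Since
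$k$ is perfect, each such $L$ is finite over a subfield with uniformizer
$\varpi$ and the same residue field. So it suffices to test the latter fields.

\begin{thm}\label{main1}
For a family $f$ and an overconvergent isocrystal $\cE$, the following
conditions are equivalent.
\begin{enumerate}
\item $\cE$ is fiberwise finite.
\item For every subfamily $X'$, in particular for $X$ itself, the systems
$\cH^q(X',\cE)$ are constructible crystals.
\end{enumerate}
\end{thm}

\begin{proof}
We use the following fact \cite[5.2.1]{Ach}. An affine scheme which is \'etale
over $\A^d$ over a field of characteristic $p$ has a finite \'etale map to
$\A^d$. So, over a dense open subset of an integral base, a smooth family has a
finite open covering all of whose non-empty intersections are finite \'etale
over affine spaces.

$(2)\Rightarrow(1)$. Spread $Z$ out to a subfamily over a smooth affine
$Y'=\ol Y'$ with $\cO(Y')\subset\kappa$. After shrinking $Y'$ and passing to a
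covering, we may assume that this subfamily is finite \'etale over $\A^d_{Y'}$
and that its $\cH^q$ are isocrystals. Lift $\Spec\kappa\to Y'$ to a map from
$\Spf\cO_L$ to a smooth lift of $Y'$, and apply Lemma \ref{homotopy}.

$(1)\Rightarrow(2)$. It suffices to treat $X$, and to prove the following claim:
\emph{if $\ol Y$ is integral and $Y\ne\emptyset$, the $\cH^q(X,\cE)$ become
overconvergent isocrystals when $Y$ is replaced by a suitable non-empty open
subset}. Indeed, Noetherian induction then gives the required partition. The
tubes of its members cover every $\tube Z$. So, by Lemma \ref{local}, all the
base change maps are bijective on stalks.

We prove the claim by induction on the relative dimension $d$. We may assume that
$\ol Y$ is affine, by intersecting the open sets obtained from a finite covering.
As $k$ is perfect, there is a finite, generically \'etale map $\ol Y\to\A^n$. We
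may assume that $Y$ is the inverse image of an open $W\subset\A^n$ and is
\'etale over it. For $Z$ over $Y$, the scheme $X\times_YZ$ is open and closed in
$X\times_WZ$. So the system attached to $X/Y$ is a direct summand of the
restriction of the system attached to $X/W$. Moreover $\cE$ is fiberwise finite
over $W$. Hence we may assume $\ol Y=\A^n$ and $Y=\{h\ne0\}$, as in Section 2.

By the \v Cech spectral sequence, we may assume that $X$ is finite \'etale over
$\A^d_Y$. By Proposition \ref{fg}, it suffices to show that $C=C(X,\cE)$ has
finitely generated cohomology after shrinking. Taking the direct image, we may
assume $X=\A^d_Y$. The case $d=0$ is clear.

For $d>0$, apply Lemma \ref{elliptic} to $M\dg{\xi^{\pm1}}\otimes\cL(-\xi)$, in
the variables $x_1,\dots,x_d$ successively. We obtain integers $m_i\ge2$ prime
to $p$ and an overconvergent module $\cG$ over $A^\dagger\dg{\xi^{\pm1}}$ such
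that, for $u=\sum x_i^{m_i}-1$,
\[
\cD\simeq[\cG\xrightarrow{\ \pa_\xi\ }\cG][-d].
\]
By Lemma \ref{homotopy}, applied at each step, this remains true after
shrinking, and also after the base change from $A^\dagger$ to $L$. The divisor
$X_u$ is smooth over $Y$. Over $L$, both $C$ and $C_u$ have finite dimensional
cohomology by (1). By Proposition \ref{dwork} over $L$, so does $\cG_L$.

Push $\cG$ forward along the finite \'etale map
$\xi\mapsto\xi^p+\xi^{-1}$ from $\G_m$ to $\A^1$, and apply Theorem \ref{curve}.
We see that $\cD$ has finitely generated cohomology after shrinking. The same
holds for $C_u$ by the induction hypothesis. By Proposition \ref{dwork}, it holds
for $C$.
\end{proof}

\begin{prop}\label{examples}
$\cE$ is fiberwise finite in each of the following cases.
\begin{enumerate}
\item $\cE$ has a Frobenius structure.
\item $\cE$ is the tensor product of an overconvergent isocrystal on
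$(f^{-1}(Y),\ol X)$ and of Kummer isocrystals $(\cO,d+a_i\,dg_i/g_i)$, where the
$g_i$ are units on $X$ and the $a_i\in\Z_p$ are algebraic over $\Q$. In
particular, this covers every $\cE$ if $X\to Y$ is proper.
\end{enumerate}
\end{prop}

\begin{proof}
(1) is Kedlaya's finiteness theorem \cite[1.2.1]{Ke1}. For (2) we follow
\cite{Be3}, and use induction on $\dim Z$. Finite extensions of $L$ are
harmless. By excision and the local Gysin isomorphism \cite{Ts1}, we may replace
$Z$ by a dense open subset. By the trace map, we may replace it by a finite
\'etale covering. So, by \cite{dJ2}, we may assume that $Z$ is the complement of
a strict normal crossing divisor in a smooth projective $\ol Z$ which maps to
$\ol X_\kappa$, and to $\PP^1$ by each $g_i$. Then $\cE$ extends to a locally
free log convergent isocrystal on $\ol Z$. Along each boundary component it has a
single exponent, which is algebraic and hence not Liouville. After a twist by the
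boundary, no exponent is a positive integer. Under these conditions log
convergent cohomology equals rigid cohomology, by \cite[1.1.1]{CaT} applied
locally on $\ol Z$. The former is finite dimensional by \cite[3.6]{Sh1}.
\end{proof}

\section{Coherence and overconvergence}

In this section, we determine when the crystals of Theorem \ref{main1} are
overconvergent isocrystals. If $\cM$ is a crystal and $\cZ_K$ is smooth, the
first infinitesimal neighborhood of the diagonal gives a connection on
$\cM_\cZ$, which is compatible with pull-backs.

\begin{lem}\label{basic}
\begin{enumerate}
\item On a subset of a smooth adic space over $K$, a horizontal map between
locally free modules of finite rank has locally constant rank.
\item In a normal flat formal scheme, the tube of a connected locally closed
subset of the special fiber is connected.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Near a point, the map and the connections extend to an affinoid. There the
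cokernel is coherent with a connection, hence locally free. (2) The formal
completion along the subset is normal and connected. So its generic fiber is
connected \cite[7.4.1]{dJ1}, and it is dense in the tube.
\end{proof}

\begin{thm}\label{main2}
Let $\cM$ be a constructible crystal on $(Y,\ol Y)$, for example
$\cH^q(X,\cE)$ with $\cE$ fiberwise finite. Then $\cM$ is an overconvergent
isocrystal if and only if, for every smooth affine curve $C\to Y$ with a smooth
formal lift $\cC$, its value on $(C,C,\cC)$ is coherent. It suffices that this
holds \'etale locally on $C$.
\end{thm}

\begin{proof}
The condition is clearly necessary. For the converse, note that a constructible
function on a variety is locally constant if it is so along all smooth curves.
So we may assume that $\cM$ has constant rank $R$. We may also assume that
$\ol Y$ is closed in $\cY=\widehat\A^n$. We show that $\cM_\cY$ is free near a
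given $t\in\tube Y$.

A basis of the stalk at $t$, and its connection matrix, extend to an affinoid
neighborhood $T\subset\tube{\ol Y}$. We get a horizontal map
$\varphi:\cO^R\to\cM_\cY$ on $T\cap\tube Y$. Put $\cT=\Spf\cO(T)^\circ$, which
is normal. Its reduced special fiber maps to $\ol Y$. Let $Z$ be the inverse
image of $Y$, so that $\tube Z_\cT=T\cap\tube Y$. By Lemma \ref{basic}, the rank
of $\varphi$ is constant on the tube of each connected component of the inverse
image of each stratum. So it defines a constructible function on $Z$.

Let $C\to Z$ be a connected smooth affine curve over which $\cM$ is coherent.
Embed $C$ in some $\cT\times\widehat\A^m$ as a closed subscheme. Its tube is
smooth and connected, and $\cM$ is locally free on it. So the pull-back of
$\varphi$ has constant rank. It follows that the rank of $\varphi$ is locally
constant on $Z$, hence on $\tube Z$. Thus it equals $R$ near $t$, and $\varphi$
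is an isomorphism there.
\end{proof}

\begin{rem}
For proper $X\to Y$, coherence over smooth curves is the case of
\cite[5.13]{Sh1} with trivial log structures and empty boundary. So Theorems
\ref{main1} and \ref{main2} and Proposition \ref{examples} give Berthelot's
conjecture for pairs over $\Spf V$, with arbitrary coefficients and on all
triples (cf.\ \cite{Qin}). In particular, they contain \cite[5.15]{Sh1} for this
base.
\end{rem}

In the rest of this section, we assume that $\cE$ is fiberwise finite and that
$X\to Y$ has pure relative dimension $d$.

\begin{lem}\label{top}
Let $Y=\ol Y$ be a connected smooth affine curve with a smooth lift $\cY$.
\begin{enumerate}
\item If $X$ is affine, then $\cH^q(X,\cE)=0$ for $q>d$, and $\cH^d(X,\cE)_\cY$
is of finite type.
\item Let $\cM$ be a constructible crystal with $\cM_\cY$ of finite type. Then
its rank at each closed point is at most its generic rank. If its rank is
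constant, then $\cM$ is an isocrystal.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The vanishing follows from Lemma \ref{local}. Put $T=\cY_K$ and
$\cM=\cH^d(X,\cE)_\cY$. Choose a classical point $t_S$ in the tube of each
(connected) stratum $S$. By base change, the fiber of $\cM$ at $t_S$ is the top
cohomology of the de Rham complex over $t_S$, and $C^d(T)$ surjects onto it. So
finitely many global sections $m_i$ generate all these fibers. For each $S$, some
wedge of the $m_i$ is a non-zero section of $\det\cM|_{\tube S}$. As $\tube S$
is connected, this section has a non-zero germ everywhere.

Given $t\in T$, take $\varphi$ as in the previous proof, on a neighborhood where
the $m_i$ lie in its image. The stalks of its cokernel are free by Lemma
\ref{basic}, and each is killed by a non-zero germ. So $\varphi$ is surjective.

(2) A basis of a stalk generates the nearby stalks. The tube of a closed point is
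open and $T$ is connected, so its closure meets the tube of the open stratum.
This gives the inequality. Finally, a surjection between free modules of the same
finite rank is bijective.
\end{proof}

Below, points and hyperplanes are taken over $\ol k$, and cohomology is computed
over a finite field of definition, that is, a finite extension of $k$. We write
$\check\PP$ for the space of hyperplanes in $\PP^N$.

\begin{prop}\label{lefschetz}
Assume that $Y$ is a point and that $X$ is locally closed in $\PP^N$. For $H$ in
a dense open subset of $\check\PP$, the map
$H^q_\rig(X,\cE)\to H^q_\rig(X\cap H,\cE)$ is bijective for $q<d-1$ and
injective for $q=d-1$.
\end{prop}

\begin{proof}
We may assume $Y=\Spec k$. The assertion says that a cone is acyclic in degrees
$\le d-2$. So, by the \v Cech spectral sequence, we may assume that $X$ is
affine, contained in $\A^N$, and that $x_1,\dots,x_d$ are \'etale coordinates on
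it. Lift the $x_i$, and put $u=s_0+\sum_{i=1}^Ns_ix_i$. By Bertini's theorem and
Theorem \ref{main1}, there is a dense open $W=\{h(s)\ne0\}\subset\A^{N+1}$ such
that $X\times W$ and its divisor $u=0$ are smooth over $W$, and their $\cH^q$ are
overconvergent isocrystals on $(W,\PP^{N+1})$. By Proposition \ref{dwork}, it
suffices to prove that $H^q(\cD)=0$ for $q\le d$.

The complex $\cD$ is the cokernel of the injective map $1-hv$ on the Koszul
complex $\widetilde\cD$ of the operators $\pa_\xi+\pi u$ and
$\pa_i+\pi\xi\pa_i(u)$ $(1\le i\le d)$ on $M\dg{s,v,\xi^{\pm1}}$. These
operators have the form $\pi(s_0-\Theta_0)$ and $\pi\xi(s_i-\Theta_i)$. Here
$-\pi\Theta_0$ is the action of $\pa_\xi$ on the twist by
$\cL(\xi\sum_{j\ge1}s_jx_j)$, and $-\pi\xi\Theta_i$ is the action of $\pa_i$ on
the twist by $\cL(\xi\sum_{j>d}s_jx_j)$. So Lemma \ref{division} eliminates
$s_0,\dots,s_d$ in turn. Thus $\widetilde\cD$ has cohomology only in degree
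$d+1$, where it is
\[
M\dg{s_{d+1},\dots,s_N,\xi^{\pm1}}\dg v .
\]
On this space $h$ acts coefficientwise with respect to $v$. Looking at the lowest
power of $v$, we see that $1-hv$ is injective on it. The assertion follows.
\end{proof}

Now fix an immersion $X\to\PP^N_Y$ which is an affine morphism. For example, $X$
may be affine over $Y$, or the complement of a Cartier divisor in a closed
subscheme of $\PP^N_Y$. For $y\in Y(\ol k)$, let $\chi_i(y)$ be the Euler
characteristic of $\cE$ on the intersection of $X_y$ with $i$ general
hyperplanes. By Theorem \ref{main1} and generic flatness, this is a well-defined
constructible function of $y$. It vanishes for $i>d$. We put
\[
\delta_i=(-1)^{d-i}(\chi_i-2\chi_{i+1}+\chi_{i+2}),\qquad
\delta=\sum_{i=0}^d\delta_i .
\]

\begin{thm}\label{main3}
The functions $\delta_i$ are non-negative and lower semicontinuous. Moreover,
the following conditions are equivalent.
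\begin{enumerate}
\item $\delta$ is locally constant.
\item All the $\chi_i$ are locally constant.
\item There is a constructible $\Sigma\subset Y\times\check\PP^{d+1}$, dense in
every fiber over $Y$, with the following property. For each pair $(Y',\ol Y')$
over $(Y,\ol Y)$ and each family of hyperplanes $(H_1,\dots,H_{d+1})$ over $Y'$
which lies in $\Sigma$, the schemes $X_{Y'}\cap H_1\cap\dots\cap H_i$
$(0\le i\le d)$ are smooth over $Y'$ and all their $\cH^q$ are overconvergent
isocrystals.
\end{enumerate}
Under these conditions, each $\cH^q(X,\cE)$ is an overconvergent isocrystal on
$(Y,\ol Y)$.
\end{thm}

\begin{proof}
For $I\subset\{1,\dots,d+1\}$, put $H_I=\bigcap_{j\in I}H_j$. Let $\Sigma_0$ be
the set of $(y,H_1,\dots,H_{d+1})$ satisfying the following conditions for all
$I$. The scheme $X_y\cap H_I$ is smooth of codimension $|I|$ in $X_y$, or empty.
Its $i$-th invariant is $\chi_{i+|I|}(y)$ for all $i$. The conclusion of
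Proposition \ref{lefschetz} holds for it and for each $H_j$ with $j\notin I$. By
Theorem \ref{main1}, $\Sigma_0$ is constructible. By Proposition
\ref{lefschetz}, it is dense in every fiber.

First let $Y=\ol Y$ be a connected smooth affine curve. The complement of a
constructible set which is dense in every fiber has dimension at most
$\dim\check\PP^{d+1}$, and its closure contains no fiber. So, \'etale locally on
$Y$, such a set contains a constant tuple $(H_j)$. Fix one in $\Sigma_0$.

Suppose that $X$ is affine, and put $X_i=X\cap H_1\cap\dots\cap H_i$. The map
$\cH^q(X_i,\cE)\to\cH^q(X_{i+1},\cE)$ is bijective for $q<d-i-1$ and injective
for $q=d-i-1$, since this holds on the fibers. Let $\cQ_i$ be its cokernel in
the latter degree. Then
\[
\varepsilon_i:=(-1)^{d-i}(\chi_i-\chi_{i+1})
=\rk\cH^{d-i}(X_i,\cE)+\rk\cQ_i .
\]
Both crystals on the right are of finite type on $\cY$ by Lemma \ref{top}(1). By
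Lemma \ref{top}(2), $\varepsilon_i$ is lower semicontinuous, and both are
isocrystals if it is constant. So, if all the $\chi_i$ are constant, descending
induction on $i$ shows that all the $\cH^q(X_i,\cE)$ are isocrystals.

For general $X$ and $J\ne\emptyset$, the scheme
$U_J=X\setminus\bigcup_{j\in J}H_j$ is affine. By excision and the local Gysin
isomorphism \cite{Ts1}, its $i$-th invariant is
$\sum_{I\subset J}(-1)^{|I|}\chi_{i+|I|}$. In particular $\delta_i$ is the
function $\varepsilon_i$ of $U_{\{1\}}$. The $U_{\{j\}}$ cover $X$. So, if the
$\chi_i$ are constant, the affine case and the \v Cech spectral sequence show
that the $\cH^q(X,\cE)$ are isocrystals.

Now let $Y$ be arbitrary. Semicontinuity of a constructible function can be
tested on smooth curves, so the first assertion follows. Hence (1) implies that
each $\delta_i$ is locally constant, which is equivalent to (2). Clearly (2)
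implies (1). The case of curves and Theorem \ref{main2} show that (2) implies the
last assertion. Applying this to the linear sections, we get (3) with
$\Sigma=\Sigma_0$. Finally assume (3). Over a curve, choose \'etale locally a
constant tuple in $\Sigma\cap\Sigma_0$. Then $\chi_i$ is an alternating sum of
ranks of isocrystals, which gives (2).
\end{proof}

In two cases we obtain an exact criterion for $f$ alone. The second is a theorem
of Deligne--Laumon type without Frobenius structure.

\begin{cor}
\begin{enumerate}
\item If $X\to Y$ is affine, then $\cH^d(X,\cE)$ is an overconvergent isocrystal
if and only if $\dim H^d_\rig(X_y,\cE)$ is locally constant.
\item If $X$ is the complement of a relative effective Cartier divisor in a
smooth projective curve over $Y$, then the $\cH^q(X,\cE)$ are overconvergent
isocrystals if and only if $\chi(X_y,\cE)$ is locally constant.
\end{enumerate}
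\end{cor}

\begin{proof}
(1) follows from Lemma \ref{top} and Theorem \ref{main2}. In (2), $\chi_1$ is
the sum, over the components of the fiber, of the degree times the rank of $\cE$.
So it is locally constant, and Theorem \ref{main3} applies.
\end{proof}

\begin{rem}
The geometric hypotheses cannot be dropped. Let $\cE$ be trivial and $Y=\A^1$,
with coordinate $t$.

(1) Smoothness is needed in Theorem \ref{main1}. If $X$ is the origin, then
$\cH^0$ on $\widehat\A^1$ is the direct image of the structure sheaf of the open
unit disc. It has a non-zero stalk in the tube of $\G_m$, over which the family
is empty.

(2) Linear sections are needed in Theorem \ref{main3}. Let $X$ be the disjoint
union of the surface $tz=x(x-1)$ and $\A^1\times\G_m$. Then $X\to Y$ is smooth
and affine, and every fiber consists of two affine lines. But $\cH^0$ has a
direct summand whose rank drops at $t=0$.

(3) The immersion has to be affine. Remove from $\PP^2_Y$ a closed point over
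$t=0$. Remove from a second copy two sections which meet only over $t=0$. Put the
two results in disjoint planes of $\PP^5_Y$. Then
$(\chi_0,\chi_1,\chi_2)=(4,4,2)$ everywhere, but the Euler characteristic of the
first component jumps.
\end{rem}

\end{document}
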